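# Ferromagnetic-string correlation function of spin-1/2 XXZ chain at arbitrary distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground-state correlation functions of the spin-1/2 $XXZ$ chain on $n$ adjacent sites are $n$-fold integrals with complex integrands. For the probability $P(n)$ that all $n$ spins point up, we transform this integral, for every $n$, into the partition function of a two-colour gas. The new integrand is non-negative when $\Delta>0$. For the Heisenberg chain we deduce $P(n)=n^{-1/12+o(1)}C^{-n^2}$ with the conjectured constant $C$. We also prove the conjectured Gaussian rate for all $0\le\Delta\le1$ and almost all $-1<\Delta<0$. For $\Delta>1$ we obtain both the rate and the amplitude.

## 1. Introduction

We consider the spin-1/2 $XXZ$ chain with anisotropy $\Delta>-1$,
$$H=\sum_j\left[S^x_jS^x_{j+1}+S^y_jS^y_{j+1}+\Delta S^z_jS^z_{j+1}\right].$$
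Its ground-state correlation functions on $n$ adjacent sites are known as $n$-fold integrals [1, 2, 3]. Kato, Shiroishi, Takahashi and Sakai [4] evaluated them for $n\le4$ as polynomials in one-dimensional integrals. The polynomial structure was later established in general [5]. Explicit formulas have since been extended to fourth neighbors [6] and to further short-range operators [7]. Such formulas are produced one $n$ at a time, and they have not given the behavior at large $n$.

The aim stated in the introduction of [4] is to treat arbitrary $n$ exactly and then derive the asymptotics without assumptions. This paper does so for the main example of [4], the emptiness formation probability
$$P(n)=F\left[{}^{+\cdots+}_{+\cdots+}\right]=\Big\langle\prod_{j=1}^n\big(S_j^z+\tfrac12\big)\Big\rangle .$$
Until now this had been achieved at $\Delta=0$ [8] and $\Delta=1/2$ [9].

For $\Delta=\cos\pi\nu$ with $0\le\nu<1$, Korepin, Lukyanov, Nishiyama and Shiroishi [10] conjectured that $P(n)\simeq{\rm const}\cdot n^{-\gamma}C^{-n^2}$. Here $\gamma=\frac1{12}+\frac{\nu^2}{3(1-\nu)}$, and their constant can be written as
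$$\log C=\frac12\int_0^\infty\Big(1-\frac1{\cosh\pi k}\Big)r(k)\frac{dk}k,\qquad r(k)=\coth\frac{\pi k}2-\coth\frac{\pi k}{2\nu}.\tag{1.1}$$
At $\nu=0$ the second $\coth$ is replaced by 1. Kitanine, Maillet, Slavnov and Terras [11] obtained this rate, and its analogue for $\Delta>1$, by a heuristic saddle-point argument. Jordan and Abanov [12] recently recovered (1.1) within a hydrodynamic approximation. The rigorous result for general $\Delta$, due to Crawford, Ng and Starr [13], is that $-\log P(n)$ is of order $n^2$, with constants that do not match.

We take the multiple integrals of [1, 2, 3], as recorded in [4], as our starting point and prove the following. Throughout, $n\ge2$ in all estimates, and $K$ denotes constants independent of $n$.

**Theorem.**

(i) *For $\Delta=1$,*
$$P(n)=n^{-1/12+o(1)}\,C^{-n^2},\qquad C=\frac{\Gamma(1/4)^2}{\pi\sqrt{2\pi}}.$$

(ii) *Let $-1<\Delta\le1$ and let $C$ be given by (1.1). Then $P(n)\le n^KC^{-n^2}$. If $0\le\Delta\le1$, or $\Delta=-\cos(\pi/m)$ with $m=3,4,\dots$, then also $P(n)\ge n^{-K}C^{-n^2}$. For all other $\Delta$ outside a set of Hausdorff dimension zero,*
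$$\log P(n)=-n^2\log C+O(\log^3n).$$

(iii) *Let $\Delta=\cosh\pi\phi>1$ and $q=e^{-2\pi\phi}<1$. Then $P(n)=(\mathcal A_n+o(1))\,C^{-n^2}$, where*
$$\log C=\frac{\pi\phi}2+\sum_{m\ge1}\frac{q^m(1-q^m)}{m(1+q^{2m})},\qquad 
\mathcal A_n=\frac{\sum_{j\in\mathbb Z+n/2}q^{j(j+1)}}{\sum_{j\in\mathbb Z}q^{j(j+1)/2}\ \prod_{m\ge1}(1+q^{2m})}.\tag{1.2}$$

The amplitude $\mathcal A_n$ depends only on the parity of $n$.

We begin with the symmetrized integral of [14] and use the known expansion of the Izergin determinant into Cauchy determinants (see e.g. [15]). The new step is to move each term of this expansion onto its own contours. All two-body factors then become positive.

The paper is organized as follows. The new representation is derived in §2 for the massless case and in §3 for the massive case. Parts (ii), (i) and (iii) are proved in §4, §5 and §6. Appendix A collects facts on unitary matrix integrals, and Appendix B contains a change of variables used in §5.

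## 2. General representation in the massless case

Put $s(x)=\nu^{-1}\sinh\nu x$, with $s(x)=x$ at $\nu=0$, and write $x_{jl}=x_j-x_l$. Define
$$P(n;b)=\prod_{j=1}^n\int_{\mathbb R-\pi i/2}\frac{dx_j}{2\pi i}\,e^{b(x_j+\pi i/2)}\ U(x)\,T(x),\tag{2.1}$$
$$U=\frac{\prod_{j<l}\sinh x_{jl}}{\prod_j\sinh^nx_j},\qquad T=\prod_{j<l}\frac{s(x_j)\,s(x_l+\pi i)}{s(x_{jl}-\pi i)}.$$
The formula of [2, 3, 4] is $P(n)=P(n;0)$.

Besides $\nu=0$, we allow complex $\nu$ in the disc $\mathcal D=\{{\rm Re}(1/\nu)>1\}$, which contains $(0,1)$. Up to powers of the variables, $|UT|$ is bounded by a constant times $e^{-\sum|x_j|}$, because $\sum_{j<l}|x_{jl}|\le(n-1)\sum|x_j|$. Hence (2.1) is holomorphic for $\nu\in\mathcal D$ and $|{\rm Re}\,b|<1$, and it is bounded in $b$ on closed substrips.

We introduce
$$f(y)=\frac{\sinh y}{s(y)},\qquad w(y)=\frac{s(y)^2}{s(y+\pi i)s(y-\pi i)}=\frac{\sinh^2\nu y}{\sinh^2\nu y+\sin^2\pi\nu},\qquad c=\frac\nu{\sin\pi\nu},$$
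$$S(\tau)=\sum_{\sigma\in\{\pm1\}^n}e^{\tau\sum\sigma_j}\prod_{j<l,\ \sigma_j=\sigma_l}w(y_{jl}),$$
$$Z(a,\tau)=\frac1{n!}\Big(\frac c{2\pi}\Big)^n\int_{\mathbb R^n}e^{a\sum y_j}\,\frac{\prod_{j<l}f(y_{jl})}{\prod_jf(y_j)^n}\,S(\tau)\,d^ny.\tag{2.2}$$
We call $\sigma_j$ the colour of $y_j$.

**Proposition 1.** *For either sign, if $|{\rm Re}(b\pm\nu)|<1-{\rm Re}\,\nu$, then*
$$P(n;b)=Z\big(b\pm\nu,\ \pi i(b/2\pm\nu)\big).\tag{2.3}$$
*In particular, $P(n)=Z(\nu,\pi i\nu)$ for $0<\Delta\le1$.*

*proof.* Let $T_\xi$ be $T$ with numerator $\prod_{j<l}s(x_j-\xi_l)s(x_l-\xi_j+\pi i)$. By Proposition C.1 of [14], its alternating sum over permutations of the $x_j$ is
$$\frac{\prod_{j,l}s(x_j-\xi_l)s(x_j-\xi_l+\pi i)}{\prod_{j<l}s(x_{jl}-\pi i)s(x_{jl}+\pi i)s(\xi_l-\xi_j)}\ \det\left[\frac1{s(x_j-\xi_l)s(x_j-\xi_l+\pi i)}\right].\tag{2.4}$$
Expand each row by the identity
$$\frac{s(\pi i)}{s(x)s(x+\pi i)}=\frac{e^{\pm\nu x}}{s(x)}-\frac{e^{\pm\nu(x+\pi i)}}{s(x+\pi i)}.$$
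Set $(y_j,z_j)=(x_j,x_j+\pi i)$ if $\sigma_j=+$, and $(y_j,z_j)=(x_j+\pi i,x_j)$ if $\sigma_j=-$. Each term of the expansion contains the Cauchy determinant
$$\det\frac1{s(z_j-\xi_l)}=\frac{\prod_{j<l}s(z_{jl})s(\xi_l-\xi_j)}{\prod_{j,l}s(z_j-\xi_l)}.$$
Therefore, at $\xi=0$, (2.4) equals
$$s(\pi i)^{-n}\sum_\sigma\prod_j(-\sigma_j)e^{\pm\nu z_j}s(y_j)^n\prod_{j<l}\frac{s(z_{jl})}{s(x_{jl}-\pi i)s(x_{jl}+\pi i)}.$$

For equal colours the last fraction is $w(y_{jl})/s(y_{jl})$. For different colours we have $x_{jl}=y_{jl}+\sigma_j\pi i$ and $z_{jl}=y_{jl}+2\sigma_j\pi i$, so the fraction is $1/s(y_{jl})$.

The function $U$ changes sign when one variable is shifted by $\pi i$, so $U(x)=U(y)\prod\sigma_j$. Moreover
$$-\frac1{2\pi i\,s(\pi i)}=\frac c{2\pi},\qquad z_j=y_j+\sigma_j\pi i,\qquad x_j+\frac{\pi i}2=y_j+\sigma_j\frac{\pi i}2 .$$
This gives (2.3), except that $y_j$ runs over $\mathbb R-\sigma_j\pi i/2$.

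Finally, move all variables of one colour to the real axis together. The arguments of $w$ stay real. The function $f$ is holomorphic for $|{\rm Im}\,y|\le\pi$, and $1/f$ is holomorphic for $|{\rm Im}\,y|\le\pi/2$, so no pole is crossed. Up to powers, each term is bounded by a constant times $|e^{(b\pm\nu)\sum y_j}|\,e^{-(1-{\rm Re}\,\nu)\sum|y_j|}$. This justifies both the splitting and the shift. ∎

At $\Delta=1$ every term of $Z(0,0)$ is positive, since $f=\sinh y/y$ and $w=y^2/(y^2+\pi^2)$. For other $\Delta$ the phases are controlled as follows.

**Proposition 2.** *Let $0\le\nu<1$ and $|\alpha|<\pi/2$, and define real $t$ by $\sinh t=\tan\alpha$. For distinct real $y_j$,*
$$S(i\alpha)\ge S(0)^2/S(t)>0 .$$

*proof.* The matrix $M_{jl}=s(\pi i)/s(y_{jl}+\pi i)$ is Hermitian. Its principal minors are $\det M_I=\prod_{j<l\in I}w(y_{jl})>0$, so it is positive definite. Thus
$$S(\tau)=e^{-n\tau}\sum_Ie^{2\tau|I|}\det M_I\det M_{I^c}.$$

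Borcea and Brändén [16] proved that $\sum_Iz^{|I|}\det M_I\det M'_{I^c}$ has only real zeros when $M$ is positive definite and $M'$ is Hermitian. Our coefficients are positive, so the zeros are negative numbers $-\rho_j$. Since $S$ is even,
$$S(\tau)^2=S(\tau)S(-\tau)=S(0)^2\prod_j(1+\lambda_j\sinh^2\tau),\qquad\lambda_j=\frac{4\rho_j}{(1+\rho_j)^2}\in(0,1].$$
The real function $S(i\alpha)$ therefore has no zero for $|\alpha|<\pi/2$, and so it is positive there. The inequality follows from
$$(1-\lambda\sin^2\alpha)(1+\lambda\tan^2\alpha)=1+\lambda(1-\lambda)\sin^2\alpha\tan^2\alpha\ge1.\qquad∎$$

## 3. General representation in the massive case

Let $\nu=i\phi$ and $q=e^{-2\pi\phi}$, and let $\vartheta_1,\vartheta_2$ be the Jacobi theta functions of nome $q^{1/2}$. For the translation-invariant ground state, $P(n)$ is given by (2.1) with $b=0$, with each contour shortened to one period $\pi/\phi$, and with $U$ replaced by [3, 4]
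$$W(x)=\frac{\vartheta_2(\phi\sum x_j)}{\vartheta_2(0)}\,\frac{\prod_{j<l}\vartheta(x_{jl})}{\prod_j\vartheta(x_j)^n},\qquad\vartheta(x)=\frac{\vartheta_1(\phi x)}{\phi\,\vartheta_1'(0)}.$$
We keep the definitions of $w$, $c$ and $S$, and now put
$$f(y)=\frac{\vartheta(y)}{s(y)}=\prod_{m\ge1}\frac{(1-q^me^{2i\phi y})(1-q^me^{-2i\phi y})}{(1-q^m)^2},\qquad\Omega(Y)=\cos\phi Y\ \frac{\vartheta_2(\phi Y)}{\vartheta_2(0)}.$$

**Proposition 3.** *For $\Delta>1$,*
$$P(n)=\frac1{n!}\Big(\frac c{2\pi}\Big)^n\int_{[0,\pi/\phi]^n}\Omega\Big(\sum y_j\Big)\frac{\prod_{j<l}f(y_{jl})}{\prod_jf(y_j)^n}\,S(-\pi\phi)\,d^ny,\tag{3.1}$$
*and the integrand is non-negative.*

*proof.* Like $U$, the function $W$ changes sign under $x_j\to x_j+\pi i$. The algebra of Proposition 1 thus applies, with the extra factor $\vartheta_2(\phi Y)/\vartheta_2(0)$, where $Y=\sum y_j$. Each term is periodic in every variable, $f$ is entire, and $f\ne0$ for $|{\rm Im}\,y|<\pi$. Hence the contours can be moved as before.

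Averaging over $y\to-y$ turns $e^{\nu Y}$ into $\cos\phi Y$. Finally, $\vartheta_2(z)/\cos z>0$ for real $z$, by the product formula for $\vartheta_2$. ∎

## 4. The Gaussian decay in the massless case

We compare (2.2) with other gases. By a *gas* $A$ we mean a pair of kernels
$$v(x)=\int_0^\infty(\cos kx-1)(r_+-r_-)\frac{dk}k,\qquad u(x)=2\int_0^\infty\cos kx\ r_-\frac{dk}k .$$
The functions $r_\pm(k)$ are continuous and positive, satisfy $r_\pm\asymp k^{\mp1}$ as $k\to0$, and tend to 1 exponentially as $k\to\infty$. Then $v$ is smooth and $O(|x|)$. There is also a unique $c_A>0$ for which $u(x)+2\log|c_Ax|$ is smooth and vanishes at 0.

Put $V_{\sigma\sigma}=v+u$ and $V_{\sigma,-\sigma}=v$. Let
$$\mu(y)=\frac1{2\pi\cosh(y/2)},\qquad\hat\mu(k)=\frac1{\cosh\pi k},\qquad\beta=\frac n2\mu .$$
For a configuration of $n$ coloured points, let $\delta_\sigma$ be the counting measure of colour $\sigma$ minus $\beta(y)dy$. The weight of the configuration is
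$$W_A=\frac1{n!}\Big(\frac{c_A}{2\pi}\Big)^n\exp\Big(-\frac12\sum_{\sigma,\sigma'}\iint'V_{\sigma\sigma'}(y-y')\,d\delta_\sigma\,d\delta_{\sigma'}\Big).$$
The prime omits the interaction of each point with itself. We write $Z_A(t)=\int e^{t\sum\sigma_j}W_A$, where $\int$ includes the sum over colours.

Introduce the quadratic form
$$A(\delta)=\int_0^\infty\big(r_+|\hat\delta_++\hat\delta_-|^2+r_-|\hat\delta_+-\hat\delta_-|^2\big)\frac{dk}k .$$
The difference of two such forms is finite even on point measures. Its diagonal terms account exactly for the factors $c_A^n$, so that
$$W_B=W_A\,e^{-\frac12(B-A)(\delta)}.\tag{4.1}$$
We need three gases.

*The $XXZ$ gas* has $v=-\log|f|$ and $u=-\log|w|$. The product formula for $\sinh$ and the identity $\log(1+x^2/a^2)=2\int_0^\infty(1-\cos kx)e^{-ak}dk/k$ give
$$r_+=\cosh\pi k\ {\rm Re}\,r,\qquad r_-=(\cosh\pi k-1)\,{\rm Re}\,r .$$
These are positive for $\nu\in\mathcal D\cup\{0\}$, because $|\coth z|\le\coth{\rm Re}\,z$. They also give $(v+u/2)*\mu=v$ and $\frac12\int v\,\mu=-\log|C|$. Expanding the exponent of $W_A$, we find
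$$|Z(a,\tau)|\le|C|^{-n^2}Z_A({\rm Re}\,\tau)\qquad({\rm Re}\,a=0),\tag{4.2}$$
with equality if $a=0$ and $\nu,\tau$ are real.

*The circular gas* $A_0$ has $v_0=-\log\cosh^2(x/4)$ and $u_0=-\log\tanh^2(x/4)$. Thus $r_\pm=(\coth\pi k)^{\pm1}$ and $c_{A_0}=1/4$. Under the map $\theta=2\arctan(\sigma e^{y/2})$,
$$\frac{|d\theta|}{2\pi}=\frac{\mu\,dy}2,\qquad|e^{i\theta}-e^{i\theta'}|^2=\frac{4\,e^{-V^0_{\sigma\sigma'}(y-y')}}{\cosh(y/2)\cosh(y'/2)}.$$
The uniform measure on the circle has zero logarithmic potential there. It follows that $W_{A_0}$ is exactly the eigenvalue density of a Haar matrix in $U(n)$. We denote its probability and expectation by $\mathbb P_0$ and $\mathbb E_0$.

*The weak gas* $B$ has $v=\varepsilon v_0$ and $u=-\log\tanh^2\kappa x$, where $\varepsilon>0$ and $\kappa\ge1$. Thus
$$r_-=\tanh\frac{\pi k}{4\kappa},\qquad r_+=r_-+\frac{2\varepsilon}{\sinh2\pi k},\qquad c_B=\kappa .$$
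Any gas $A$ satisfies $r^A_\pm\ge r^B_\pm$ for large $\kappa$ and small $\varepsilon$. Then $W_A\le W_B$ by (4.1). One choice of $B$ serves all $XXZ$ gases with $\nu$ in a compact subset of $\mathcal D$.

From now on $R=2\log n$.

**Proposition 4.** *For every gas and all real $t$, $Z_A(t)\le n^{K\cosh t}$.*

*proof.* It suffices to treat the weak gas.

First we decouple the colours. Let $\psi$ be the convolution of $\psi_0=2\log(1+(|y|-R)_+)$ with the standard Gaussian density. Then $\psi\ge\max(0,\psi_0-2)$ and $n\int\psi\mu\le K$. The measure $\bar\delta=\delta_++\delta_-$ has mass zero, and $\|\psi_0'\|_2^2=8$. By Plancherel and Cauchy–Schwarz,
$$\Big|\int\psi\,d\bar\delta\Big|^2\le K\int_0^\infty e^{-k^2}|\hat{\bar\delta}|^2\frac{dk}{k^2}\le K\iint v_0\,d\bar\delta\,d\bar\delta .$$
Hence $\frac\varepsilon2\iint v_0\,d\bar\delta\,d\bar\delta\ge\sum\psi(y_j)-K$. It follows that $Z_B(t)\le K\,\Xi(t)\,\Xi(-t)$, where
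$$\Xi(t)=\sum_{N=0}^n\frac{e^{t(N-n/2)}}{N!}\Big(\frac\kappa{2\pi}\Big)^N\int e^{-H_u-\sum\psi(y_j)}d^Ny,\qquad H_u=\frac12\iint'u\ d(\rho-\beta)\,d(\rho-\beta).$$
Here $\rho$ is the counting measure of $y_1,\dots,y_N$.

Next we remove the distant points. We have $u\ge0$, and $u*\beta(y)\le Kne^{-|y|/2}\le K$ for $|y|>R$. Also $\int_{|y|>R}e^{-\psi}\le K$. After dropping their repulsion, the points outside $[-R,R]$ contribute a factor at most $\exp(Ke^t)$. For the remaining points we drop $\psi$.

Finally we periodize. For $\ell\ge2R+1$ put $\theta=2\pi x/\ell$ and $\lambda=\pi^2/2\kappa\ell$. Then
$$u_\ell(x):=\sum_{j\in\mathbb Z}u(x+j\ell)=\lambda-\log|1-e^{i\theta}|^2-2\sum_{m\ge1}\frac{d_m}m\cos m\theta,\qquad d_m=1-\tanh m\lambda .$$
The kernel $\tilde u=u_\ell-u$ is non-negative. For points in $[-R,R]$ we therefore have
$$H_{u_\ell}+\tfrac N2\tilde u(0)-H_u\le\frac12\iint\tilde u\,(d\rho\,d\rho+d\beta\,d\beta)\le Ke^{-\ell/2}\Big[\Big(\sum_je^{|y_j|/2}\Big)^2+n^2\ell\Big].\tag{4.3}$$
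The right side is bounded if $\ell=4R$.

Letting $x\to0$ in the series for $u_\ell$ gives $\lambda-2\sum d_m/m=2\log(2\pi/\kappa\ell)+\tilde u(0)$. With $\omega_m=\int e^{im\theta}d\beta$ and the notation of Appendix A, this yields
$$\frac1{N!}\Big(\frac\kappa{2\pi}\Big)^Ne^{-H_{u_\ell}-N\tilde u(0)/2}\,d^Ny=\exp\Big(-\frac\lambda2\big(N-\tfrac n2\big)^2+\sum_m\frac{d_m|X_m|^2}m\Big)\,d\mathsf m_{N,\omega}.$$
Extend the integration to a full period and apply (A.2). The integral over $U(N)$ contributes at most $\prod_m\coth m\lambda\le e^{\pi^2/8\lambda}=e^{\kappa\ell/4}$. Summing over $N$, we obtain
$$Z_B(t)\le K\ell\,\exp\Big(\frac{\kappa\ell}2+\frac{2\kappa\ell\,t^2}{\pi^2}+K\cosh t\Big).\qquad∎\tag{4.4}$$

**Proposition 5.** *For every gas, $Z_A(0)\ge n^{-K}$.*

*proof.* Let $J_{\sigma\sigma'}=V_{\sigma\sigma'}-V^0_{\sigma\sigma'}+2\log4c_A$, so that $J_{\sigma\sigma}(x)=O(x^2)$ at 0. The added constant does not change the quadratic form, since $\delta_++\delta_-$ has mass zero. By (4.1), Jensen's inequality and the two-point function of $U(n)$,
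$$\log Z_A(0)\ge-\frac12\mathbb E_0(A-A_0)(\delta)=\frac12\iint J\ \frac{\sin^2\frac n2(\theta-\theta')}{\sin^2\frac12(\theta-\theta')}\,\frac{d\theta\,d\theta'}{4\pi^2}.$$
In the variables $y,y'$, the measure multiplying $J$ has density at most $\min\big(e^{V^0},\,n^2\mu(y)\mu(y')\big)$. On $[-2R,2R]^2$ use $|J|e^{V^0}\le Ke^{-|y-y'|/3}$. Outside this square use $|J|\le K(1+|y|+|y'|)$. Both parts are $O(R)$. ∎

*Corollary.* *For $0\le\nu<1$ and real $a,\alpha$ with $|a|<1-\nu$ and $|\alpha|<\pi/2$,*
$$Z(a,i\alpha)\ge n^{-K}C^{-n^2}.\tag{4.5}$$

*proof.* Averaging over $y\to-y$ replaces $e^{a\sum y_j}$ by $\cosh(a\sum y_j)\ge1$. Proposition 2 and Cauchy–Schwarz then give $Z(a,i\alpha)\ge Z(0,0)^2/Z(0,t)$. Now apply Propositions 4 and 5. ∎

We can now prove part (ii) of the Theorem.

*The range $0<\Delta\le1$.* The lower bound is (4.5) combined with Proposition 1. At $\nu=0$ the upper bound is Proposition 4.

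*The upper bound for $\nu\in\mathcal D$.* On each of the lines ${\rm Re}\,b=\pm{\rm Re}\,\nu$, one of the two formulas (2.3) has ${\rm Re}\,a=0$. By (4.2) and Proposition 4, on these lines
$$|P(n;b)|\le|C|^{-n^2}n^{K\cosh(\pi\,{\rm Im}\,b/2)}.$$
For large $K'$ the function
$$G(b)=C^{n^2}P(n;b)\,n^{-K'\cos(\pi b/2)}$$
therefore has modulus at most 1 on both lines, and it is bounded between them. The maximum principle gives
$$|C^{n^2}P(n)|\le n^{K'},\quad\text{locally uniformly in }\nu\in\mathcal D.\tag{4.6}$$

*The points $\nu=1-1/m$, $m\ge2$.* Take $x_j=\lambda_j-\pi i/2$ and real $\xi_l$. The entries of the determinant (2.4) are then proportional to $1/(\cosh2\nu(\lambda_j-\xi_l)-\cos\pi\nu)$. The Fourier transform of this kernel is proportional to
$$\frac{m\sinh z}{\sinh mz}=\prod_{j\ge1,\ m\nmid j}\Big(1+\frac{m^2z^2}{\pi^2j^2}\Big)^{-1},\qquad z=\frac{\pi k}{2m\nu}.$$
A kernel with such a transform is totally positive [17]: the determinant is non-negative for increasing $\lambda_j$ and $\xi_l$.

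Hence the symmetrized integrand of $P(n)$ has constant phase, and $|G(b)|\le C^{n^2}P(n)$ for imaginary $b$. Fix $b_0\in(2\nu-1,\nu)$. By (2.3) and (4.5), $G(b_0)\ge n^{-K}$. The three-lines theorem on $0\le{\rm Re}\,b\le\nu$ gives $n^{-K}\le(C^{n^2}P(n))^{1-b_0/\nu}$, which is the lower bound. The case $m=2$ is $\Delta=0$.

*The remaining $\nu$.* Take discs $D_0\Subset D_1\Subset D_2\Subset\mathcal D$ with $1/4\in D_0$. The holomorphic function $g_n(\nu)=C^{n^2}P(n)$ satisfies $|g_n|\le n^K$ on $D_2$ and $g_n(1/4)\ge n^{-K}$. By Jensen's formula it has $O(\log n)$ zeros $\nu_j$ in $D_1$.

Divide $g_n$ by the corresponding Blaschke factors of $D_2$. The quotient obeys the same two bounds in modulus and has no zeros in $D_1$. Harnack's inequality then gives
$$\log|g_n(\nu)|\ge-K\log n+\sum_j\log|\nu-\nu_j|\qquad(\nu\in D_0).$$
Thus $\log|g_n(\nu)|\ge-K\log^3n$ outside $O(\log n)$ discs of radius $n^{-\log n}$. Since $\sum_nn^{-s\log n}\log n<\infty$ for every $s>0$, the points lying in infinitely many of these discs form a set of dimension zero. Exhausting $\mathcal D$ by countably many $D_0$ completes the proof of (ii).

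## 5. In the case of $\Delta=1$

Let $A_1$ be the $XXZ$ gas at $\nu=0$, so that $C^{n^2}P(n)=Z_{A_1}(0)$. The value of $C$ in (i) is (1.1) at $\nu=0$ [10]. For any gas define
$$\gamma(A)=\frac2\pi\int_0^\infty\log(r_+r_-)\,dk .$$
Then $\gamma(A_0)=0$, and
$$\gamma(A_1)=\frac2\pi\int_0^\infty\log(1+e^{-2\pi k})\,dk=\frac1{12}.$$
For the weak gas, $\gamma(B)\to-2\kappa$ as $\varepsilon\to0$. The combination $A_t=(1-t)A_0+tA_1$ is a gas for $t$ in an open interval $I\supset[0,1]$.

Let $\mathcal G_p$ be the set of configurations with $|\delta_\sigma((-\infty,x])|\le(\log n)^p$ for all $x$ and $\sigma$. We need two facts about it. The first is
$$\int_{\mathcal G_p}W_B\le n^{2\kappa+o(1)}\qquad\text{for the weak gas and fixed }p.\tag{5.1}$$
Indeed, on $\mathcal G_p$ an integration by parts gives $\sum_{|y_j|\le R}e^{|y_j|/2}\le Kn(\log n)^{p+1}$. So (4.3) is bounded already for $\ell=2R+\sqrt R$, and the proof of (4.4) applies with this $\ell$.

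The second is
$$\int_{\mathcal G_2^c}W_{A_t}=O(n^{-M})\qquad\text{for every }M\text{ and every }t\in I.\tag{5.2}$$
Under $\mathbb P_0$, the number of points in an arc is a sum of independent Bernoulli variables [18], with variance $O(\log n)$. An exponential moment bound and a union bound over $O(n)$ arcs give $\mathbb P_0(\mathcal G_2^c)\le n^Ke^{-\log^2n}$. Choose $a>1$ with $at\in I$. By (4.1) and Hölder's inequality, the left side of (5.2) is at most $Z_{A_{at}}(0)^{1/a}\,\mathbb P_0(\mathcal G_2^c)^{1-1/a}$. Proposition 4 now gives (5.2).

The following comparison is proved in Appendix B.

**Proposition 6.** *Let each of $A,B$ be a weak gas or one of the $A_t$. For every $h>0$ one can attach to each configuration a pair $\xi=(\xi_+,\xi_-)$ of smooth densities of mass zero, independent of $B$, with the following property. Given $\eta>0$, for all small $h$ there is $p$ such that, for large $n$,*
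$$\int_{\mathcal G_p}W_B\ \ge\ n^{\gamma(A)-\gamma(B)-\eta}\int_{\mathcal G_2}W_A\,e^{-\frac12(B-A)(\delta-\xi)}.\tag{5.3}$$

*Upper bound.* Take $A=A_t$ and a weak gas with $r^B_\pm\le r^A_\pm$. The exponential in (5.3) is then at least 1. Use (5.1) and (5.2), and let $\eta$ and $\varepsilon$ tend to zero. This gives
$$Z_{A_t}(0)\le n^{-\gamma(A_t)+o(1)}\qquad(t\in I).\tag{5.4}$$

*Lower bound.* Fix $s>0$ with $-s\in I$. Apply (5.3) with $A=A_0$ and $B=A_t$, for $t=1$ and $t=-s$, using the same $h$. With $Y=(A_1-A_0)(\delta-\xi)$ we get
$$Z_{A_t}(0)\ge n^{-\gamma(A_t)-\eta}\ \mathbb E_0\big[1_{\mathcal G_2}e^{-tY/2}\big].$$
For $t=-s$, (5.4) shows that $\mathbb E_0[1_{\mathcal G_2}e^{sY/2}]\le n^{2\eta}$ for large $n$. By Markov's inequality, $Y\le(6\eta/s)\log n$ with probability tending to 1. The case $t=1$ then gives
$$Z_{A_1}(0)\ge\tfrac12\,n^{-1/12-\eta-3\eta/s}.$$
Since $\eta$ is arbitrary, this and (5.4) prove part (i).

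## 6. The amplitude in the massive case

In (3.1), regard the points $e^{2i\phi y_j}$ of colour $\pm$ as the eigenvalues of $M_\pm\in U(N_\pm)$, where $N_\pm=n/2\pm j$. Put $p^\pm_m={\rm tr}\,M_\pm^m$. With $\theta=2\phi y$ we have
$$\frac{c\,dy}{2\pi}=\frac{q^{1/2}}{1-q}\frac{d\theta}{2\pi},\qquad w=\frac{q\,|1-e^{i\theta}|^2}{|1-qe^{i\theta}|^2},\qquad\log f=\sum_{m\ge1}\frac{2q^m(1-\cos m\theta)}{m(1-q^m)}.$$
There are $n^2/4+j^2-n/2$ pairs of equal colour. Weyl's integration formula thus gives
$$P(n)=\sum_jq^{n^2/4+j(j+1)}\iint\Omega\,\exp\sum_{m\ge1}\frac{q^m}m\Big(|p_m^+|^2+|p_m^-|^2-\frac{|p_m^++p_m^--n|^2}{1-q^m}\Big)\,dM_+dM_-,$$
where $j=-n/2,\dots,n/2$. Completing the square at $\omega_m=nq^m/(1+q^{2m})$ produces the constant $C$ of (1.2):
$$C^{n^2}P(n)=\sum_jq^{j(j+1)}\iint\Omega\,e^Q\,d\mathsf m_{N_+,\omega}\,d\mathsf m_{N_-,\omega},\tag{6.1}$$
$$Q=\sum_{m\ge1}\frac{q^m}m\Big(|X_m^+|^2+|X_m^-|^2-\frac{|X_m^++X_m^-|^2}{1-q^m}\Big).$$

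We find the limit of $\mathsf m_{N,\omega}$ for $N=n/2+O(1)$. Let $z$ be a fixed sequence with finite support, and let $b$ be the function in (A.4) for the sequence $\omega+z$. The function
$$1+\frac4n\sum_m\omega_m\cos m\theta=1+2\sum_m\frac{\cos m\theta}{\cosh2\pi\phi m}$$
is proportional to the periodization of $\mu$, so it is strictly positive. Hence, for a small fixed $\epsilon>0$ and some $c'>0$,
$$\log|b(e^{\epsilon+i\theta})|=-2\sum_m\frac{\omega_m}m\sinh m\epsilon\,\cos m\theta+O(1)\le N\epsilon-c'n+O(1).$$

Thus $|b_{N+k}|\le Ke^{-c'n-k\epsilon}$, and by (A.4) the mass of $\mathsf m_{N,\omega+z}$ tends to 1. The same holds for $N-1$. By (A.1) and (A.3), for every integer $l$,
$$\int(\det M)^l\exp\Big(2\,{\rm Re}\sum_m\frac{\bar z_mX_m}m\Big)d\mathsf m_{N,\omega}\ \longrightarrow\ \delta_{l,0}\exp\sum_m\frac{|z_m|^2}m .$$
So the $X_m/\sqrt m$ converge in law to independent standard complex Gaussians, and $\det M$ converges to an independent uniform phase.

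Choose $1<a<1/q$. By (A.2), the integral of $e^{aQ}$ is at most $\prod_m(1-aq^m)^{-2}$, uniformly in $n$ and $j$. Also by (A.2), $\int|X_m|^2d\mathsf m\le Km$, so the tail of the series $Q$ is uniformly small in $L^1$. We may therefore pass to the limit in (6.1), both inside the integral and under the sum.

For each $m$, the Gaussian integrals over $X^+_m-X^-_m$ and $X^+_m+X^-_m$ give
$$(1-q^m)^{-1}\Big(1-q^m+\frac{2q^m}{1-q^m}\Big)^{-1}=\frac1{1+q^{2m}}.$$
The factor $\Omega$ is a continuous function of $\det M_+\det M_-$. Its mean over a uniform phase is $q^{1/8}/\vartheta_2(0)=1/\sum_{j\in\mathbb Z}q^{j(j+1)/2}$. This proves part (iii).

## 7. Conclusion

We have rewritten the $n$-point function $F[{}^{+\cdots+}_{+\cdots+}]$, for all $n$, as a two-colour gas and derived its long-distance behavior. For the Heisenberg chain this proves both the rate and the exponent conjectured in [10]. In the massive regime it gives the amplitude as well.

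Some questions remain open. For $-1<\Delta<0$ we have not removed the exceptional set from the lower bound. For $|\Delta|<1$ our argument does not identify $\gamma$. Nor have we shown that the prefactor in the massless regime converges. The spin-spin correlation functions lie outside the present method, which relies on the determinant (2.4).

## Appendix A. Unitary matrix integrals

Let $\omega=(\omega_m)_{m\ge1}$ decay exponentially. For $M\in U(N)$ put $p_m={\rm tr}\,M^m$ and $X_m=p_m-\omega_m$. With $dM$ the normalized Haar measure, define
$$d\mathsf m_{N,\omega}=\exp\Big(\sum_m\frac{2\,{\rm Re}\,\bar\omega_mp_m-|\omega_m|^2}m\Big)dM .$$
Directly from the definition,
$$\exp\Big(2\,{\rm Re}\sum\frac{\bar z_mX_m}m\Big)d\mathsf m_{N,\omega}=\exp\Big(\sum\frac{|z_m|^2}m\Big)d\mathsf m_{N,\omega+z}.\tag{A.1}$$

Following Gessel [19], write the density as $|\sum_\lambda a_\lambda s_\lambda(M)|^2$, where $s_\lambda$ are Schur functions. Cauchy's identity gives $\sum|a_\lambda|^2=1$. The $s_\lambda$ with at most $N$ rows are orthonormal, and the others vanish. Hence the total mass satisfies $|\mathsf m_{N,\omega}|\le1$.

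Average (A.1) over independent complex Gaussians $z_m$ with $E|z_m|^2=md_m$, first for finitely many $m$. For $0\le d_m<1$ we obtain
$$\int\exp\Big(\sum\frac{d_m|X_m|^2}m\Big)d\mathsf m_{N,\omega}\le\prod_m(1-d_m)^{-1}.\tag{A.2}$$

For $l\ge1$, $(\det M)^ls_\lambda$ is a Schur function with exactly $N$ rows. Cauchy–Schwarz and complex conjugation therefore give
$$\Big|\int(\det M)^l\,d\mathsf m_{N,\omega}\Big|^2\le1-|\mathsf m_{N-1,\omega}|\qquad(l\ne0).\tag{A.3}$$

Finally, let $b(\zeta)=\sum_kb_k\zeta^k=\exp\sum_m(\omega_m\zeta^{-m}-\bar\omega_m\zeta^m)/m$. The Geronimo–Case–Borodin–Okounkov formula [20] states that $|\mathsf m_{N,\omega}|=\det(1-HH^*)$, where $H=(b_{N+i+j+1})_{i,j\ge0}$. Since $|b|=1$ on the unit circle, $\|H\|\le1$. Hence
$$|\mathsf m_{N,\omega}|\ge1-\sum_{k\ge1}k\,|b_{N+k}|^2.\tag{A.4}$$

## Appendix B. Proof of Proposition 6

We use a change of variables of the kind introduced for log-gases by Johansson and developed by Leblé and Serfaty [21], and we average it over a finite-dimensional family. A quantity is called *moderate* if it is bounded by a power of $\log n$. It is called *negligible* if it is $O(e^{-c\sqrt{\log n}})$ for some $c>0$. All kernels involved are explicit. At infinity, $V'$ has limits and $V'',V'''$ are $O(x^{-2})$.

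*The family.* Put $L=R-\sqrt R$. Let $\chi$ be the convolution of $1_{[0,1]}$ with a smooth probability density of small support. Then $\hat\chi\ne0$ on $[-\pi,\pi]$, and $\hat\chi(2\pi l)=0$ for integers $l\ne0$.

Let $E$ be the space of pairs $g=(g_+,g_-)$ for which $g_+\pm g_-$ are real combinations of those $\chi(x/h-j)$ that are supported in $[-L,L]$. We use the coefficients as coordinates. The matrix $A_E$ of the form $g\mapsto A(g')$ consists of two Toeplitz blocks of size $2L/h+O(1)$. Up to a factor independent of $A$, their symbols at the angle $hk\in[-\pi,\pi]$ are
$$a^A_\pm(k)=\sum_{l\in\mathbb Z}|\hat\chi(hk_l)|^2\,|k_l|\,r^A_\pm(|k_l|),\qquad k_l=k+2\pi l/h .$$
They are bounded, and are at least a constant times $k^2$. So $A_E$ and $A_E^{-1}$ have moderate norms.

Szegő's first limit theorem [22] says that the logarithm of such a determinant, divided by its size, tends to the mean of the logarithm of the symbol. Thus
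$$\frac1{2\log n}\log\frac{\det A_E}{\det B_E}\ \longrightarrow\ \frac2\pi\int_0^{\pi/h}\log\frac{a^A_+a^A_-}{a^B_+a^B_-}\,dk.\tag{B.1}$$
As $h\to0$ at fixed $k$, the terms with $l\ne0$ are $O(h)$. Also
$$|\log(a^A_\pm/a^B_\pm)(k)|\le\sup_{k'\ge k}|\log(r^A_\pm/r^B_\pm)(k')|\le Ke^{-ck}.$$
By dominated convergence, the right side of (B.1) tends to $\gamma(A)-\gamma(B)$.

*The change of variables.* Let $g\in E$ be moderate, and let $F$ be the distribution function of $\beta$. Define $\Phi_\sigma$ by $(F+g_\sigma)\circ\Phi_\sigma=F$, so that $\Phi_\sigma$ maps $\beta$ to $\beta+g'_\sigma$. On $[-L,L]$ we have $\beta\ge e^{\sqrt R/2}/K$, and all derivatives of $\log\beta$ are bounded. Hence $\Phi_\sigma-{\rm id}$ is supported in $[-L,L]$ and has negligible $C^4$ norm.

Let $\mathcal T_g$ move each point of colour $\sigma$ by $\Phi_\sigma$. It sends $\delta$ to $\Phi_*\delta+g'$. In particular, it maps $\mathcal G_2$ into some $\mathcal G_p$.

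Put
$$\Lambda_{\sigma\sigma'}(x,x')=V^B_{\sigma\sigma'}(\Phi_\sigma x-\Phi_{\sigma'}x')-V^B_{\sigma\sigma'}(x-x').$$
This function is smooth, and $\Lambda_{\sigma\sigma}(x,x)=-2\log\Phi'_\sigma(x)$. The Jacobian $\mathcal J_g$ of $\mathcal T_g$ therefore supplies exactly the omitted diagonal terms. With sums over colours understood,
$$\frac{\mathcal J_g\,W_B\circ\mathcal T_g}{W_B}=\exp\Big(-\frac12\iint\Lambda\,d\delta\,d\delta-\int(V^B*g')\circ\Phi\ d\delta-\frac12B(g')\Big).$$

The function $\Lambda$ vanishes when both variables lie outside $[-L,L]$. Its first derivatives and $(1+(x-x')^2)\,\partial_x\partial_{x'}\Lambda$ are uniformly negligible. Integrating by parts in both variables shows that $\iint\Lambda\,d\delta\,d\delta$ is negligible on $\mathcal G_2$.

In the same way, the middle integral differs negligibly from the bilinear form $B(\delta,g')=\int V^B*g'\,d\delta$, which is moderate on $\mathcal G_2$. Together with (4.1), this gives, uniformly on $\mathcal G_2$,
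$$\mathcal J_g\,W_B\circ\mathcal T_g=W_A\exp\Big(-\frac12\big[(B-A)(\delta)+2B(\delta,g')+B(g')\big]+o(1)\Big).\tag{B.2}$$

*The average.* Define $\xi\in\{e':e\in E\}$ by $A(\xi,e')=A(\delta,e')$ for all $e\in E$. It does not depend on $B$. By the estimates above, on $\mathcal G_2$ the vector $\xi$ is moderate and $\xi\circ\mathcal T_g-\xi-g'$ is negligible. For every configuration,
$$\det(A_E/2\pi)^{1/2}\int_Ee^{-\frac12A(g'-\xi)}\,dg=1 .$$

Insert this identity in $\int_{\mathcal G_p}W_B$. Restrict to $|g|\le(\log n)^{K}$ and to configurations in $\mathcal T_g\mathcal G_2$, and change variables by $\mathcal T_g$. By (B.2),
$$\int_{\mathcal G_p}W_B\ge(1-o(1))\det(A_E/2\pi)^{1/2}\int_{\mathcal G_2}W_A\int_{|g|\le(\log n)^K}e^{-\frac12\Pi(g)}\,dg,$$
$$\Pi(g)=(B-A)(\delta)+2B(\delta,g')+B(g')+A(\xi).$$

The minimizer of $\Pi$, the norm of $B_E^{-1}$ and $\dim E$ are all moderate. For large $K$ the inner integral is therefore
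$$(1-o(1))\det(B_E/2\pi)^{-1/2}e^{-\frac12\min\Pi}.$$
Taking $g'=-\xi$ shows that $\min\Pi\le(B-A)(\delta-\xi)$. With (B.1), this proves (5.3). ∎

## References

1. M. Jimbo, K. Miki, T. Miwa and A. Nakayashiki, Phys. Lett. A **168** (1992) 256.
2. M. Jimbo and T. Miwa, J. Phys. A **29** (1996) 2923.
3. N. Kitanine, J. M. Maillet and V. Terras, Nucl. Phys. B **567** (2000) 554.
4. G. Kato, M. Shiroishi, M. Takahashi and K. Sakai, arXiv:cond-mat/0402625.
5. H. Boos, M. Jimbo, T. Miwa, F. Smirnov and Y. Takeyama, arXiv:hep-th/0601132; M. Jimbo, T. Miwa and F. Smirnov, J. Phys. A **42** (2009) 304018.
6. F. Göhmann, R. Kleinemühl and A. Weiße, arXiv:2104.10071.
7. K. Fukai, arXiv:2611.20181.
8. M. Shiroishi, M. Takahashi and Y. Nishiyama, J. Phys. Soc. Jpn. **70** (2001) 3535.
9. N. Kitanine, J. M. Maillet, N. A. Slavnov and V. Terras, J. Phys. A **35** (2002) L385.
10. V. E. Korepin, S. Lukyanov, Y. Nishiyama and M. Shiroishi, Phys. Lett. A **312** (2003) 21.
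11. N. Kitanine, J. M. Maillet, N. A. Slavnov and V. Terras, J. Phys. A **35** (2002) L753; arXiv:hep-th/0505006.
12. C. Jordan and A. G. Abanov, arXiv:2612.19162.
13. N. Crawford, S. Ng and S. Starr, arXiv:1410.3928.
14. N. Kitanine, J. M. Maillet, N. A. Slavnov and V. Terras, Nucl. Phys. B **641** (2002) 487.
15. S. O. Warnaar, Compos. Math. **144** (2008) 271.
16. J. Borcea and P. Brändén, Duke Math. J. **143** (2008) 205.
17. I. J. Schoenberg, J. Analyse Math. **1** (1951) 331.
18. J. B. Hough, M. Krishnapur, Y. Peres and B. Virág, Probab. Surv. **3** (2006) 206.
19. I. M. Gessel, J. Combin. Theory A **53** (1990) 257.
20. J. S. Geronimo and K. M. Case, J. Math. Phys. **20** (1979) 299; A. Borodin and A. Okounkov, Integral Equations Operator Theory **37** (2000) 386.
21. K. Johansson, Duke Math. J. **91** (1998) 151; T. Leblé and S. Serfaty, Geom. Funct. Anal. **28** (2018) 443.
22. U. Grenander and G. Szegő, *Toeplitz Forms and Their Applications* (University of California Press, 1958).
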